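\documentclass{amsart}
\numberwithin{equation}{section}
\usepackage{amssymb,amsmath,enumerate}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand\cA{{\mathcal A}}
\newcommand\cC{{\mathcal C}}
\newcommand\cE{{\mathcal E}}
\newcommand\cH{{\mathcal H}}
\newcommand\cL{{\mathcal L}}
\newcommand\cP{{\mathcal P}}
\newcommand\cU{{\mathcal U}}
\newcommand\bB{{\mathbb B}}
\newcommand\bN{{\mathbb N}}
\newcommand\bR{{\mathbb R}}
\newcommand\bT{{\mathbb T}}
\newcommand\bZ{{\mathbb Z}}
\newcommand\ve{\varepsilon}
\newcommand\vf{\varphi}
\newcommand\vx{{\mathsf v}}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\vol}{vol}
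\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Typical piecewise hyperbolic maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study piecewise $\cC^{1+\alpha}$ uniformly hyperbolic maps with any number of expanding and contracting directions. We assume neither injectivity, nor a bound on the complexity, nor transversality between the discontinuities and the cones. We prove that, for almost every position of the discontinuities, such a map has finitely many physical measures. They are SRB measures, they mix exponentially up to a period, their basins cover almost every point, and their convex hull is stable under deterministic and random perturbations. For the same maps the complexity is subexponential, and every H\"older potential has finitely many ergodic equilibrium states.
\end{abstract}
\keywords{Piecewise hyperbolic maps, SRB measures, equilibrium states, typical properties.}
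\maketitle

\tableofcontents

\section{Introduction}

A smooth uniformly hyperbolic attractor carries finitely many physical measures, which describe almost every orbit and mix exponentially fast up to a period. Discontinuities, which are common in models from mechanics and control, can destroy this picture. One would like to know that they do so only exceptionally. This is the analogue, for discontinuous hyperbolic maps, of Palis' conjecture on the finiteness of attractors \cite{Pal}. S.~Jain and C.~Liverani \cite{JL} propose to approach the multidimensional problem through its two extreme cases, contracting and expanding, and they treat the first. Here we address the general case, in which expansion and contraction are both present.

For \emph{piecewise contractions} the expected behaviour is asymptotic periodicity, although Cantor attractors occur \cite{LN}. It was established for almost every parameter by H.~Bruin and J.~Deane \cite{BD} for conformal affine maps of the plane, and by A.~Nogueira, B.~Pires and R.~Rosales \cite{NPR} on the interval. In \cite{JL} it is shown to be open and dense among piecewise injective smooth contractions of any dimension. J.~P.~Gaiv\~ao and B.~Pires \cite{GP} obtain it almost everywhere in transversal families, provided that the number of itineraries is robustly subexponential. They apply this to affine maps in \cite{GP,GP2}.

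For \emph{piecewise expanding maps} in dimension at least two, absolutely continuous invariant measures exist when the expansion dominates the complexity of the partition \cite{Sau}, and for all piecewise affine maps \cite{Ts2}. M.~Tsujii \cite{Ts1} and J.~Buzzi \cite{Bu1} found $\cC^r$ examples with no such measure, while W.~Cowieson \cite{Co} proved existence for topologically generic maps. J.~Buzzi and O.~Sarig \cite{BS} studied equilibrium states under the assumption that the boundary of the partition has smaller pressure than the whole system.

With \emph{both expansion and contraction}, the general results are conditional. Ya.~Pesin \cite{Pe} and E.~Sataev \cite{Sat} construct SRB measures under hypotheses on the measure of the set of points that come close to the discontinuities. Exponential mixing is due to L.-S.~Young \cite{Y1} on surfaces and to N.~Chernov \cite{Ch} in higher dimension. A spectral theory was developed by M.~Demers and C.~Liverani \cite{DL} on surfaces, and by V.~Baladi and S.~Gou\"ezel \cite{BG} in any dimension under a bunching condition. The measure of maximal entropy on surfaces is treated in \cite{De}. These works on mixing require a bound on the complexity, and they require the discontinuities to be transversal to one of the cone fields (see the discussion in the introduction of \cite{BG}). The latter requirement fails on open sets of maps, so it cannot be arranged by a perturbation.

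We prove that for typical maps none of these hypotheses is needed. Fix the branches of a piecewise hyperbolic map in $\bR^d$ and translate its partition, whose boundary we take here to be piecewise smooth. Then, outside a set of translations of Hausdorff dimension at most $d-1$, the map has finitely many physical measures, which are SRB, exponentially mixing up to a period, and attract almost every point. Moreover, all H\"older potentials simultaneously have finitely many ergodic equilibrium states. The branches may be degenerate in the contracting directions and their images may overlap. We know of no earlier genericity theorem for general piecewise hyperbolic maps with both kinds of directions, even on surfaces.

The proof has two parts. The first shows that, typically, orbit segments whose midpoint is exponentially close to the discontinuities have smaller pressure than the system, by an amount that does not depend on the potential. As in \cite{BD,GP,JL}, we extend the branches and consider together the itineraries of all nearby parameters. In \cite{BD,GP} these itineraries are few. Here they are exponentially many, so we show only that a small \emph{fraction} of their weight comes close to the discontinuities. This suffices because pressure is upper semicontinuous in the parameter.

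The second part turns this gap into an exact Markov structure with exponential tails. That a pressure gap should produce such a structure is a known principle \cite{Bu2,BS,Cl,BCS}, and our free times are a symbolic version of the points of a Pesin set. The construction below is two-sided and does not depend on how the discontinuities cut stable or unstable manifolds. This is why transversality to the cones plays no role.

Section~\ref{sec:results} contains the definitions and the statements. In Section~\ref{sec:markov} we build the Markov structure and study equilibrium states. Section~\ref{sec:phys} deals with physical measures and their stability. In Section~\ref{sec:typ} we prove that the gap is typical. Three appendices contain the extension of the branches, the results we quote, and a distortion estimate.

\section{Settings and results}\label{sec:results}

Let $M$ be a complete Riemannian manifold without boundary, of dimension $d=d_u+d_s\ge1$, with volume $\Leb$, and let $\alpha\in(0,1]$. We allow $d_u=0$ and $d_s=0$; the space $\bR^0$ is a point of volume one. The letter $C$ denotes constants that may change from line to line.

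\begin{defin}[Piecewise hyperbolic map]\label{def:ph}
Let $X\subset M$ be compact and nonempty. A map $f:X\to X$ is \emph{piecewise hyperbolic} if there are a Borel partition $\{P_i\}_{i=1}^m$ of $X$, compact sets $K_i$ with $P_i\subset K_i\subset X$ (usually $K_i=\overline{P_i}$), and open sets $U_i\supset K_i$, with the following properties.
\begin{itemize}
\item There are $\cC^{1+\alpha}$ maps $f_i:U_i\to M$, the \emph{branches}, with $f=f_i$ on $P_i$ and $f_i(K_i)\subset\mathring X$.
\item Over each $U_i$ there is a continuous splitting $TM=E^u\oplus E^s$, of dimensions $d_u$ and $d_s$, with a continuous Euclidean norm on each summand.
\item There is $\lambda\in(0,1)$ such that, for $x\in U_i\cap f_i^{-1}(U_j)$, $v\in T_xM$ and $v'=D_xf_i\,v$,
\begin{equation}\label{eq:H}
\max\{|v^u|,|v'^s|\}\le\lambda\max\{|v^s|,|v'^u|\}.
\end{equation}
Here $v$ is decomposed according to $U_i$, and $v'$ according to $U_j$.
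\end{itemize}
The set $\Delta=\bigcup_{i\ne j}K_i\cap K_j$ is the set of \emph{walls} of $f$.
\end{defin}

Inequality \eqref{eq:H} is the usual cone condition in adapted norms. The cone $\{|v^s|\le|v^u|\}$ is strictly invariant and expanded, and vectors whose image lies in the opposite cone are contracted. The splittings need not be invariant, and the branches need not be locally injective.

\begin{defin}[Physical and SRB measures]
The \emph{basin} of a probability measure $\mu$ is the set of $x\in X$ such that $\frac1n\sum_{k<n}\delta_{f^kx}\to\mu$ weakly. The measure is \emph{physical} if its basin has positive volume. An ergodic invariant measure is \emph{SRB} if its natural extension has absolutely continuous conditional measures on local unstable manifolds.
\end{defin}

\begin{defin}[Exponential mixing]
An invariant measure $\mu$ is \emph{exponentially mixing up to a period} if $\mu=\frac1p\sum_{j<p}f^j_*\mu_0$, where $p\ge1$ and $\mu_0$ is $f^p$-invariant, and if for each $\beta\in(0,1]$ there are $C$ and $\theta<1$ such that
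\[
\Big|\int\psi_1\cdot\psi_2\circ f^{pn}\,d\mu_0-\int\psi_1\,d\mu_0\int\psi_2\,d\mu_0\Big|\le C\theta^n\|\psi_1\|_{\cC^\beta}\|\psi_2\|_{\cC^\beta}
\]
for all $n\ge0$ and all $\beta$-H\"older functions $\psi_1,\psi_2$.
\end{defin}

An \emph{equilibrium state} of $\psi:X\to\bR$ is an invariant probability measure that maximises $h_\mu(f)+\int\psi\,d\mu$. The \emph{complexity} $\operatorname{mult}_n(f)$ is the largest number of sequences $(i_0,\dots,i_{n-1})$ for which the closures of the sets $P_{i_0}\cap f^{-1}P_{i_1}\cap\dots\cap f^{-(n-1)}P_{i_{n-1}}$ have a common point.

Our results are organised around one condition, that $f$ has \emph{thin walls}. It is the pressure gap described in the introduction, and is stated precisely in Definition~\ref{def:thin}. The next three theorems give its consequences, and Theorem~\ref{thm:typ} says that it is typical.

\begin{thm}\label{thm:eq}
Let $f$ have thin walls.
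\begin{enumerate}[(a)]
\item No invariant probability measure gives positive mass to $\Delta$, and $\frac1n\log\operatorname{mult}_n(f)\to0$.
\item Every H\"older function on $X$ has at least one, and at most finitely many, ergodic equilibrium states. Each is exponentially mixing up to a period.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:srb}
A map with thin walls has finitely many physical measures $\mu_1,\dots,\mu_J$, and their basins cover $X$ up to a set of zero volume. Each $\mu_j$ is an ergodic SRB measure, it is exponentially mixing up to a period, and its entropy is the sum of its positive Lyapunov exponents.
\end{thm}

\begin{defin}[Perturbation]
A map $\tilde f:X\to X$ is an \emph{$\ve$-perturbation} of $f$ if there is a Borel partition $\{\tilde P_i\}_{i=1}^m$ of $X$ such that $\tilde P_i$ lies in the $\ve$-neighbourhood of $K_i$, and $\tilde f$ agrees on $\tilde P_i$ with a $\cC^1$ map $\tilde f_i:U_i\to M$ at $\cC^1$ distance at most $\ve$ from $f_i$.
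\end{defin}

\begin{thm}\label{thm:stab}
Let $f$ have thin walls, let $\psi:X\to\bR$ be continuous and let $\delta>0$. There are $\ve,\gamma,C>0$ such that, for every sequence $(\tilde f^{(k)})_{k\ge0}$ of $\ve$-perturbations of $f$, the orbits $x_{k+1}=\tilde f^{(k)}(x_k)$ satisfy
\[
\Leb\Big\{x_0\in X:\ \frac1n\sum_{k<n}\psi(x_k)>\max_j\int\psi\,d\mu_j+\delta\Big\}\le Ce^{-\gamma n}\qquad(n\ge1).
\]
\end{thm}

\begin{rem}
This contains statistical and stochastic stability. Let $\mathcal V$ be a weak neighbourhood of the convex hull of the $\mu_j$. By compactness and the Hahn--Banach theorem, finitely many inequalities $\int\psi\,d\nu\le\max_j\int\psi\,d\mu_j+\delta$ imply $\nu\in\mathcal V$. Hence, for small $\ve$, the empirical measures of almost every $x_0$ accumulate only in $\mathcal V$. In particular $\mathcal V$ contains every physical measure of an $\ve$-perturbation. By Fubini's theorem it also contains every ergodic absolutely continuous stationary measure of independent random $\ve$-perturbations.
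\end{rem}

\begin{defin}[Transversal family]\label{def:fam}
Let $T\subset\bR^k$ be bounded and let $k-1\le D<k$. Let $f_t:X_t\to X_t$, $t\in T$, be piecewise hyperbolic maps with the same branches, splittings and norms, with pieces $P_i^t\subset K_i^t$ and walls $\Delta_t$. The family is \emph{transversal with exponent $D$} if:
\begin{enumerate}[(T1)]
\item every neighbourhood of $K_i^t$ contains $K_i^{t'}$ for all $t'$ close enough to $t$;
\item there is $C$ such that, for all $x\in M$ and $\ve\in(0,1)$, the set $\{t:\dist(x,\Delta_t)\le\ve\}$ is covered by at most $C\ve^{-D}$ balls of radius $\ve$.
\end{enumerate}
\end{defin}

Condition (T2) says only that the walls move with the parameter. It does not involve the dynamics. For example, let $h$ be a Lipschitz function, and switch between two branches at a threshold: $K_1^t=X\cap\{h\le t\}$ and $K_2^t=X\cap\{h\ge t\}$. This family is transversal with $k=1$ and $D=0$.

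\begin{thm}\label{thm:typ}
In a transversal family with exponent $D$, the set of parameters $t$ for which $f_t$ does not have thin walls has Hausdorff dimension at most $D$. In particular, the conclusions of Theorems~\ref{thm:eq}, \ref{thm:srb} and~\ref{thm:stab} hold for Lebesgue almost every $t$.
\end{thm}

\begin{cor}\label{cor:dense}
Let $M$ be $\bR^d$ or $\bT^d$, and let $f$ be piecewise hyperbolic with walls of upper box dimension $D_0<d$. For small $t\in\bR^d$, define $f^{[t]}:X\to X$ by
\[
f^{[t]}(x)=f_i(x+t)-t\qquad(x\in P_i).
\]
Then $f^{[t]}$ has thin walls for all small $t$ outside a set of Hausdorff dimension at most $\max\{D_0,d-1\}$. Hence, for every integer $r\ge2$, maps with thin walls are $\cC^r$-dense among the piecewise $\cC^r$ hyperbolic maps with the given partition.
\end{cor}

\begin{cor}\label{cor:affine}
Let $A$ be any real $d\times d$ matrix without eigenvalues of modulus one. For all $b\in\bR^d$ outside a set of Hausdorff dimension at most $d-1$, the map $x\mapsto Ax+b\bmod\bZ^d$, $x\in[0,1)^d$, regarded as a map of $\bT^d$, satisfies the conclusions of Theorems~\ref{thm:eq}, \ref{thm:srb} and~\ref{thm:stab}.
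\end{cor}

\begin{rem}
The bound $d-1$ cannot be lowered in general. Let $A=\operatorname{diag}(\frac12,A_0)$ with $A_0\in SL(2,\bZ)$ hyperbolic. Choose $b_1$ so that $x\mapsto x/2+b_1\bmod1$ has irrational rotation number \cite{LN}. For all $b\in\{b_1\}\times\bR^2$, every invariant measure has an irrational rotation as a factor, so none is mixing up to a period.
\end{rem}

\begin{rem}
When $d_u=0$, a map with thin walls is Markov in the sense of \cite{JL} (Remark~\ref{rem:du0}), so Corollary~\ref{cor:dense} contains the density theorem of that paper. For $d_u>0$ we do not claim that having thin walls is an open condition; the robustness we prove is Theorem~\ref{thm:stab}. Maps with unbounded derivative, such as billiard maps, are not covered.
\end{rem}

\section{Markov structure and equilibrium states}\label{sec:markov}

\subsection{Models and thin walls}
We cut the pieces into small ones and replace the branches by globally defined maps. Write $z=(\xi,\eta)\in\bR^{d_u}\times\bR^{d_s}$ and $\|z\|=\max\{|\xi|,|\eta|\}$.

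\begin{defin}[Model]\label{def:model}
A \emph{model} of $f$ consists of the following data.
\begin{itemize}
\item Finitely many compact sets $Q_l$ covering $X$, and a set $\cA$ of pairs $a=(i,l)$, called \emph{letters}, containing all pairs for which $K_a:=K_i\cap Q_l$ is nonempty. We write $f_a=f_i$.
\item For each $a=(i,l)$, a compact neighbourhood $N_a\subset U_i$ of $K_a$, and a smooth map $\kappa_a:\bR^d\to M$ that restricts to a chart around $N_a$. Through this chart we regard $N_a$ as a subset of $\bR^d$.
\item For all $a,b\in\cA$, a $\cC^{1+\alpha}$ map $g_{ab}:\bR^d\to\bR^d$, affine outside a compact set.
\end{itemize}
We require, for some $\lambda\in(0,1)$:
\begin{enumerate}[(M1)]
\item \eqref{eq:H} holds for $v=z-\bar z$ and $v'=g_{ab}(z)-g_{ab}(\bar z)$, for all $z,\bar z\in\bR^d$;
\item for $z\in N_a$ and $z'\in N_b$, we have $g_{ab}(z)=z'$ if and only if $f_a(z)=z'$;
\item for small $\ve$, the branches of any $\ve$-perturbation are represented as in (M2) by $\cC^1$ maps $\tilde g_{ab}$ that satisfy (M1) and $\|\tilde g_{ab}-g_{ab}\|_{\cC^1}\le C\ve$.
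\end{enumerate}
\end{defin}

Models are constructed in Appendix~\ref{app:ext}. Fix one, and for $a=(i,l)$ set
\[
P_a=(P_i\cap Q_l)\setminus\bigcup_{l'<l}Q_{l'},\qquad O_a=\mathring X\setminus\bigcup_{b\ne a}K_b .
\]
The sets $P_a$ partition $X$, and \emph{itineraries} refer to this partition. The set $O_a$ is open, is contained in $P_a$, and does not meet $\Delta$.

For fixed $\eta$, the first component of $g_{ab}(\,\cdot\,,\eta)$ expands distances, so it is a diffeomorphism of $\bR^{d_u}$. Thus $g_{ab}(\xi,\eta)=(\xi',\eta')$ can be rewritten as $(\xi,\eta')=G_{ab}(\xi',\eta)$, and (M1) says that $G_{ab}$ is a $\lambda$-contraction.\footnote{This is the classical cross form of a hyperbolic map, going back to Shilnikov.} Fix $R$ so large that $\bB=\{\|z\|\le R\}$ contains each $N_a$ in its interior and is invariant under each $G_{ab}$, as well as under the corresponding maps for small perturbations.

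A \emph{virtual orbit} of a word $(w_k)_{p\le k\le q}$, where $-\infty\le p\le q\le\infty$, is a sequence $z_k=(\xi_k,\eta_k)\in\bB$ with $z_{k+1}=g_{w_kw_{k+1}}(z_k)$.

\begin{lem}\label{lem:virt}
Prescribe $\eta_p$ if $p$ is finite and $\xi_q$ if $q$ is finite, both of norm at most $R$. The word has exactly one virtual orbit with these data. Any two of its virtual orbits satisfy
\begin{equation}\label{eq:shadow}
\|z_k-\bar z_k\|\le\max\big\{\lambda^{k-p}|\eta_p-\bar\eta_p|,\ \lambda^{q-k}|\xi_q-\bar\xi_q|\big\},
\end{equation}
where the term of an infinite endpoint is zero.
\end{lem}

\begin{proof}
The equations $(\xi_k,\eta_{k+1})=G_{w_kw_{k+1}}(\xi_{k+1},\eta_k)$ define the fixed point of a $\lambda$-contraction in the supremum norm. Let $v_k=z_k-\bar z_k$. If $|v_k^u|\ge|v_k^s|$, then \eqref{eq:H} gives the same inequality at time $k+1$, and $|v_k^u|\le\lambda|v_{k+1}^u|$. Otherwise \eqref{eq:H} gives $|v_{k-1}^s|>|v_{k-1}^u|$ and $|v_k^s|\le\lambda|v^s_{k-1}|$. Iterate forwards in the first case and backwards in the second.
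\end{proof}

Let $\Omega=\cA^\bZ$, with the shift $\sigma$ and its usual metric. Each $\omega\in\Omega$ has a unique virtual orbit, and $\pi(\omega)=\kappa_{\omega_0}(z_0)$ defines a H\"older map $\pi:\Omega\to M$.

A finite word is \emph{admissible} if it has a virtual orbit with $z_k\in K_{w_k}$ for all $k$. Itineraries of finite orbit segments of $f$ are admissible, and so are subwords of admissible words. Let $\cL_n$ be the set of admissible words of length $n$. Let $\Sigma\subset\Omega$ be the subshift of sequences all of whose finite subwords are admissible.

A word $(w_k)_{|k|\le s}$ is \emph{safe} if \emph{every} one of its virtual orbits has $z_0\in O_{w_0}$. A safe word remains safe when it is extended symmetrically. Let $\cU_s\subset\cL_{2s+1}$ be the set of admissible words that are not safe.

For $\vf\in\cC^0(\Omega)$ write $S_n\vf=\sum_{k<n}\vf\circ\sigma^k$. The \emph{weight} of a word $w$ of length $n$ is
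\[
W_\vf(w)=\max\{e^{S_n\vf(\omega)}:\omega_{[0,n)}=w\},
\]
and the weight of a set of words is the sum of their weights. Since $W_\vf(ww')\le W_\vf(w)W_\vf(w')$, we can define
\[
\cP(\vf)=\lim_n\frac1n\log W_\vf(\cL_n)=\inf_n\frac1n\log W_\vf(\cL_n).
\]
This is the topological pressure of $\vf$ on $\Sigma$. Indeed, the words of $\Sigma$ are admissible. Conversely, the usual proof of the variational principle \cite[Theorem 9.10]{Wa}, applied to the sets $\cL_n$, produces an invariant measure carried by $\Sigma$ with $h_\mu+\int\vf\,d\mu\ge\cP(\vf)$.

\begin{defin}[Thin walls]\label{def:thin}
The map $f$ has \emph{thin walls} if it has a model for which there is $c>0$ such that
\begin{equation}\label{eq:gap}
\limsup_{s\to\infty}\frac1{2s+1}\log W_\vf(\cU_s)<\cP(\vf)-c\qquad\text{for all }\vf\in\cC^0(\Omega).
\end{equation}
\end{defin}

Until the end of Section~\ref{sec:phys} we assume \eqref{eq:gap}.

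\subsection{Free times}\label{sec:free}
Fix $\vf\in\cC^0(\Omega)$, subtract a constant so that $\cP(\vf)=0$, and write $W=W_\vf$. A \emph{window} of centre $k$ and radius $s$ in a word $w$ is the subword $w_{[k-s,k+s]}$. Given $L$, call a word in $\cL_n$ \emph{heavy} if it contains pairwise disjoint unsafe windows, each of radius at least $L$, of total length at least $n/8$. Let $\cH_n$ be the set of heavy words of length $n$.

\begin{lem}\label{lem:heavy}
If $L$ is large enough, then $W(\cH_n)\le Ce^{-cn/16}$ for all $n$.
\end{lem}

\begin{proof}
Choose $K\ge1$ with $W(\cL_n)\le Ke^{cn/32}$ for all $n$. Take $L\ge2$ so large that $W(\cU_s)\le e^{-c(2s+1)}$ for $s\ge L$. Fix the positions of the windows, and let $q\le n/(2L)$ be their number. Their complement consists of at most $q+1$ admissible words. So the heavy words with these positions have weight at most $K^{q+1}e^{cn/32}e^{-cn/8}$.

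The positions are determined by the set of their endpoints, which has at most $n/L$ elements. There are at most $e^{nH(1/L)}$ such sets, where $H(x)=-x\log x-(1-x)\log(1-x)$. It suffices to take $L$ with $H(1/L)+(\log K)/(2L)\le c/32$.
\end{proof}

Fix such an $L$. For a finite or infinite word, let $r_k$ be the least radius of a safe window centred at $k$ and contained in the word, with $r_k=\infty$ if there is none. A time $j$ is \emph{free} for $\omega\in\Sigma$ if
\[
r_k\le|k-j|+L\qquad\text{for all }k\in\bZ .
\]
At a free time, the constraints imposed by the walls on the past involve no letter after $j+L$, and those on the future involve no letter before $j-L$. The following graph records this independence.

\begin{defin}[Edges and paths]
An \emph{edge} of length $|e|=n\ge1$ is an admissible word $e=(e_k)_{-L\le k\le n+L}$ such that
\begin{enumerate}[(E1)]
\item $r_k\le\min\{k,n-k\}+L$ for $0\le k\le n$;
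\item for each $0<j<n$ there is $k\in[0,n]$ with $r_k>|k-j|+L$.
\end{enumerate}
It goes from the \emph{vertex} $e_{[-L,L]}$ to the vertex $e_{[n-L,n+L]}$. A \emph{path} is a finite or infinite sequence of edges, each starting at the vertex where the previous one ends. Gluing the edges along these vertices gives the \emph{word of the path}. The centres of the vertices in this word are the \emph{junctions}.
\end{defin}

There are finitely many vertices. For a finite path $\gamma$ with word $w$ and extreme junctions $0$ and $n$, put $|\gamma|=n$ and $W(\gamma)=W(w_{[0,n)})$.

\begin{lem}\label{lem:paths}
\begin{enumerate}[(a)]
\item Let $w$ be the word of a path, and let $I$ be the interval spanned by its junctions. Every virtual orbit of $w$ has $z_k\in O_{w_k}$ for $k\in I$. A time $j\in I$ is a junction if and only if $r_k\le|k-j|+L$ for all $k\in I$. In particular, the word determines the path.
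\item The words of bi-infinite paths are exactly the sequences in $\Sigma$ whose free times are unbounded in both directions. Their junctions are their free times.
\item The edges of length $n$ have total weight at most $Ce^{-cn/16}$.
\item Let $(\omega_k)_{k\ge0}$ have admissible prefixes, only finitely many of them heavy. Then there is $k_0$ such that $r_k\le k/4$ for $k\ge k_0$, and there are infinitely many $j$ with
\begin{equation}\label{eq:onesided}
r_k\le|k-j|+L\qquad\text{for all }k\ge k_0 .
\end{equation}
Moreover, some tail of $\omega$ is the word of an infinite path.
\end{enumerate}
\end{lem}

\begin{proof}
(a) By (E1), each $k\in I$ is the centre of a safe window lying inside an edge, of radius at most $L$ plus the distance from $k$ to the junctions. This gives the first claim, and the inequality at every junction. By (E2) the inequality fails at all other times.

(b) One inclusion follows from (a). For the other, let $j<j'$ be consecutive free times of $\omega\in\Sigma$. Then $\omega_{[j-L,j'+L]}$ satisfies (E1). If $j<i<j'$, then $r_k>|k-i|+L$ for some $k$. Since $j$ and $j'$ are free, $k$ lies in $[j,j']$. This is (E2).

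For (c) and (d) we use two observations. If $r_k>|k-j|+L$ with $r_k$ finite, then $j$ lies in the window of centre $k$ and radius $r_k-1\ge L$, and this window is unsafe. Also, any finite family of integer intervals has a disjoint subfamily covering at least half of its union: take a minimal subcover, and keep either its even or its odd members.

(c) By (E1) and (E2), the times $0<j<n$ of an edge are covered by unsafe windows of radius at least $L$ contained in the edge. For large $n$ we have $(n-1)/2\ge(n+2L+1)/8$, so the edge is a heavy word. Apply Lemma~\ref{lem:heavy}; the extra $2L+1$ letters change the weight by a bounded factor.

(d) If $k$ is large and $r_k>k/4$, then the window of centre $k$ and radius $s=\lfloor k/4\rfloor$ makes $\omega_{[0,k+s]}$ heavy. This gives $k_0$. Suppose that no $j\in[N,2N]$ satisfies \eqref{eq:onesided}. Then each such $j$ lies in an unsafe window of radius at least $L$, with a centre $k$ such that $|k-j|\le r_k\le k/4$. These windows lie in $[0,4N)$, so $\omega_{[0,4N)}$ is heavy. This is impossible for large $N$. Finally, consecutive large solutions of \eqref{eq:onesided} delimit edges, by the argument in (b).
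\end{proof}

\begin{lem}\label{lem:lift}
Let $\mu$ be an ergodic measure on $\Sigma$ with $h_\mu+\int\vf\,d\mu>-c/16$. Then $\mu$-almost every $\omega$ is the word of a bi-infinite path.
\end{lem}

\begin{proof}
By the theorems of Shannon--McMillan--Breiman and Birkhoff, there is $\ve>0$ such that almost every $\omega$ satisfies
\[
\mu[\omega_{[0,n)}]\le e^{n(c/16-\ve)}\,W(\omega_{[0,n)})\qquad\text{for all large }n.
\]
By Lemma~\ref{lem:heavy}, the heavy words satisfying this inequality have total measure at most $Ce^{-\ve n}$. By the Borel--Cantelli lemma, Lemma~\ref{lem:paths}(d) applies to almost every $\omega$.

The same argument for the words $\omega_{(-n,0]}$ gives $r_k\le|k|/4$ for large negative $k$. By Poincar\'e recurrence, all the $r_k$ are almost surely finite. Hence every sufficiently large solution $j$ of \eqref{eq:onesided} is free. So free times occur with positive probability, and by ergodicity they are unbounded in both directions.
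\end{proof}

\begin{proof}[\bf\em Proof of Theorem~\ref{thm:eq}(a)]
Entropy is upper semicontinuous on a subshift. Therefore $h_\mu=\inf_\vf\big(\cP(\vf)-\int\vf\,d\mu\big)$ for every invariant $\mu$ on $\Sigma$, the infimum being over continuous functions \cite[Theorem 9.12]{Wa}. Since $c$ does not depend on $\vf$, Lemma~\ref{lem:lift} applies to every ergodic $\mu$, with a suitable $\vf$. By ergodic decomposition,
\begin{equation}\label{eq:rfinite}
\mu\{r_0=\infty\}=0\qquad\text{for every invariant measure $\mu$ on $\Sigma$.}
\end{equation}
If all $r_k$ are finite, then $\pi(\sigma^k\omega)\in O_{\omega_k}$ for all $k$. By (M2), $(\pi(\sigma^k\omega))_{k\in\bZ}$ is then an orbit of $f$ with itinerary $\omega$. Conversely, a bi-infinite orbit of $f$ has an itinerary $\omega\in\Sigma$, and equals $(\pi(\sigma^k\omega))_k$ by Lemma~\ref{lem:virt}. Thus:
\begin{equation}\label{eq:bij}
\begin{minipage}{0.85\textwidth}
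$\pi_*$ is a bijection from the invariant measures of $\Sigma$ onto those of $f$, and $(\Sigma,\sigma,\mu)$ is the natural extension of $(X,f,\pi_*\mu)$.
\end{minipage}
\end{equation}
In particular $\pi_*$ preserves entropy and ergodicity, and $\pi_*\mu(\Delta)=0$.

Call $(x_k,i_k)_{k<n}$ a \emph{chain} if $x_k\in K_{i_k}$ and $x_{k+1}=f_{i_k}(x_k)$. We claim that $\#\{k<n:x_k\in\Delta\}=o(n)$, uniformly over chains. A chain gives an admissible word, in which every window centred at a visit to $\Delta$ is unsafe. Suppose that arbitrarily long chains had at least $\delta n$ such visits. A limit of the empirical measures of their words would be an invariant measure on $\Sigma$ giving mass at least $\delta$ to each of the open and closed sets $\{r_0>s\}$. This contradicts \eqref{eq:rfinite}.

Each sequence counted by $\operatorname{mult}_n(f)$ at a point $x$ gives a chain starting at $x$. These chains form a tree in which branching occurs only at points of $\Delta$. Hence there are at most $m^{o(n)}$ of them.
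\end{proof}

\subsection{Loops}\label{sec:loops}
Now let $\vf$ be H\"older, with $\cP(\vf)=0$. By Sinai's lemma \cite[Lemma 1.6]{Bo}, after adding a continuous coboundary we may assume that $\vf$ is H\"older and depends only on $\omega_{[0,\infty)}$. This changes weights by bounded factors. There is $C_0$ such that $W(ww')\ge C_0^{-1}W(w)W(w')$ for all words.

A \emph{loop} at a vertex $\vx$ is a finite path from $\vx$ to $\vx$ that does not visit $\vx$ in between. Let $\cE_\vx$ be the set of these loops, and let $\cE_\vx^k$ be the set of concatenations of $k$ of them. We consider only vertices with $\cE_\vx\neq\emptyset$.

\begin{lem}\label{lem:loops}
We have $W(\cE_\vx^k)\le C_0$ for all $k$, and $\sum_{\ell\in\cE_\vx}W(\ell)e^{\ve|\ell|}<\infty$ for some $\ve>0$.
\end{lem}

\begin{proof}
Let $F\subset\cE_\vx^k$ be finite, with lengths at most $N$. The concatenations of $q$ elements of $F$ are distinct paths, of total weight at least $(W(F)/C_0)^q$. By Lemma~\ref{lem:paths}(a), a path of length $n$ from $\vx$ to $\vx$ is determined by its word on $[0,n)$, and this word is admissible. Hence
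\[
(W(F)/C_0)^q\le\sum_{n\le qN}W(\cL_n).
\]
Since $\cP(\vf)=0$, letting $q\to\infty$ gives $W(F)\le C_0$.

Let $V$ be the set of vertices other than $\vx$ visited by loops at $\vx$. Let $a_k(\ve)$ be the sum of $W(\gamma)e^{\ve|\gamma|}$ over paths $\gamma$ with $k$ edges and all vertices in $V$. It is submultiplicative in $k$. By Lemma~\ref{lem:paths}(c), it is finite and continuous for $0\le\ve<c/16$.

For each vertex in $V$, fix a path to it from $\vx$ and a path from it to $\vx$, neither visiting $\vx$ in between. These complete each $\gamma$ to a loop of comparable weight, and each loop is obtained at most $(\#V)^2$ times. Thus $\sum_ka_k(0)\le CW(\cE_\vx)<\infty$. So $a_k(0)<1$ for some $k$, and then $a_k(\ve)<1$ for small $\ve>0$. It follows that $\sum_ka_k(\ve)<\infty$. Every loop with more than two edges consists of an edge, such a path $\gamma$, and another edge. The second claim follows.
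\end{proof}

Let $\Sigma_\vx=\{\omega\in\Sigma:0\text{ is free},\ \omega_{[-L,L]}=\vx\}$. Consider the points of $\Sigma_\vx$ that return to it infinitely often in both directions. By Lemma~\ref{lem:paths}(b), the first return map on these points is the full shift on $\cE_\vx^\bZ$. The return time $\tau$ is the length of the first loop.

The induced potential $\Phi=S_\tau\vf$ is a function on the one-sided shift $\cE_\vx^\bN$. If two sequences share their first $k\ge1$ loops, their words agree on $[0,\tau+k-1]$, so the values of $\Phi$ differ by at most $C\theta^k$ for some $\theta<1$. Also, the exponential of the $k$-th Birkhoff sum of $\Phi$ is comparable to $W(\ell_1\cdots\ell_k)$ on the cylinder $[\ell_1\cdots\ell_k]$. By Lemma~\ref{lem:loops}, Theorem~\ref{thm:gibbs} applies to $\Phi$, whose pressure is
\[
\cP_\vx=\lim_k\frac1k\log W(\cE_\vx^k)\le0 .
\]
Call $\vx$ \emph{maximal} if $\cP_\vx=0$. In that case the Gibbs measure $m_\vx$ satisfies
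\begin{equation}\label{eq:gibbs}
C^{-1}W(\ell_1\cdots\ell_k)\le m_\vx[\ell_1\cdots\ell_k]\le CW(\ell_1\cdots\ell_k).
\end{equation}
By Lemma~\ref{lem:loops}, $\tau$ has an exponential moment for $m_\vx$. So there is a unique ergodic probability measure $\mu_\vx$ on $\Sigma$ that induces on $\Sigma_\vx$ the two-sided extension of $m_\vx$.

\begin{prop}\label{prop:eq}
The ergodic equilibrium states of $\vf$ on $\Sigma$ are exactly the measures $\mu_\vx$ with $\vx$ maximal. There is at least one, and each $\pi_*\mu_\vx$ is exponentially mixing up to a period.
\end{prop}

\begin{proof}
Ergodic equilibrium states exist because entropy is upper semicontinuous. Let $\mu$ be one. By Lemma~\ref{lem:lift}, $\mu(\Sigma_\vx)>0$ for some $\vx$. Let $m'$ be the induced measure. Since $|\Phi|\le C\tau$, the formulas of Kac and Abramov show that $\Phi$ is integrable and that
\[
h_{m'}+\int\Phi\,dm'=\frac{h_\mu+\int\vf\,d\mu}{\mu(\Sigma_\vx)}=0.
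\]
By Theorem~\ref{thm:gibbs}, $\vx$ is maximal and $m'=m_\vx$. So $\mu=\mu_\vx$. The same formulas show that $\mu_\vx$ is an equilibrium state whenever $\vx$ is maximal.

Let $p$ be the greatest common divisor of the lengths of the loops at $\vx$. Let $\mu_0$ be the normalised restriction of $\mu_\vx$ to the points whose visits to $\Sigma_\vx$ occur at multiples of $p$. Then $\mu_\vx=\frac1p\sum_{j<p}\sigma^j_*\mu_0$. The system $(\sigma^p,\mu_0)$ is the natural extension of the tower over $(\cE_\vx^\bN,m_\vx)$ with height $\tau/p$, to which Theorem~\ref{thm:young} applies.

Let $\psi_1,\psi_2$ be H\"older on $\Omega$, of norm at most one. Up to a uniform error $C\theta_1^N$, with $\theta_1<1$, we can replace them by functions of $\omega_{[-pN,pN]}$ bounded by one. After composition with $\sigma^{pN}$, which does not change correlations, these are functions on the one-sided tower. On each level they depend only on the first $2pN+1$ loops. So their norms in Theorem~\ref{thm:young} are at most $C\theta_2^{-2pN}$, and the correlation at time $pn$ is at most
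\[
C\theta_1^N+C\theta_2^{-2pN}\theta_3^n .
\]
Take $N=\lfloor\ve n\rfloor$ with $\ve$ small. Since $\pi$ is H\"older, and H\"older functions on $X$ extend to $M$, the estimate passes to $f$ by \eqref{eq:bij}.
\end{proof}

\begin{proof}[\bf\em Proof of Theorem~\ref{thm:eq}(b)]
Extend the potential to a H\"older function $\psi$ on $M$. Apply Proposition~\ref{prop:eq} to $\psi\circ\pi-\cP(\psi\circ\pi)$, and use \eqref{eq:bij}. The number of vertices is finite.
\end{proof}

\section{Physical measures and stability}\label{sec:phys}

Let $\vf^u$ be the geometric potential of Lemma~\ref{lem:jac}. In this section $W=W_{\vf^u}$. For a word $w$ of length $n$, integrating the upper bound of that lemma over $\eta_0$ gives
\begin{equation}\label{eq:vol}
\Leb\{x\in X:\text{the itinerary of $x$ begins with }w\}\le CW(w).
\end{equation}
Since $X$ has nonempty interior, $\cP(\vf^u)\ge0$. We apply Section~\ref{sec:loops} to $\vf^u-\cP(\vf^u)$.

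\begin{proof}[\bf\em Proof of Theorem~\ref{thm:srb}]
Let $\vx$ be maximal. Let $\Gamma_n$ be the set of paths of length $n$ from $\vx$ to $\vx$, and let $Y_n\subset\cE_\vx^\bN$ be the disjoint union of the cylinders $[\gamma]$, $\gamma\in\Gamma_n$. By the ergodic theorem,
\begin{equation}\label{eq:renewal}
\frac1N\sum_{n\le N}\mathbf 1_{Y_n}\longrightarrow\Big(\int\tau\,dm_\vx\Big)^{-1}>0\qquad m_\vx\text{-almost everywhere.}
\end{equation}

\emph{Step 1: the pressure is zero.} Fix a \emph{past}, that is, a left-infinite sequence of loops at $\vx$ ending at time $0$. Appending $\gamma\in\Gamma_n$ gives a word $w$ on $(-\infty,n+L]$. Let $I(\gamma)\subset\bR^{d_u}$ be the set of values of $\xi_0$ over its virtual orbits. By Lemma~\ref{lem:jac},
\begin{equation}\label{eq:lower}
\vol I(\gamma)\ge C^{-1}W(\gamma).
\end{equation}
For fixed $n$, the sets $I(\gamma)$ are pairwise disjoint. Indeed, $\xi_0$ and the past determine $z_0$, by Lemma~\ref{lem:virt}. By Lemma~\ref{lem:paths}(a) and (M2), $w_{[0,n]}$ is the itinerary of $z_0$ under $f$, and it determines $\gamma$.

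All the $I(\gamma)$ lie in the ball of radius $R$, so $W(\Gamma_n)\le C$. The Gibbs property for $\vf^u-\cP(\vf^u)$ now gives $m_\vx(Y_n)\le Ce^{-n\cP(\vf^u)}$. By \eqref{eq:renewal}, $\cP(\vf^u)\le0$. Hence $\cP(\vf^u)=0$, and \eqref{eq:gibbs} holds with the present $W$. Also $h_{\mu_\vx}=-\int\vf^u\,d\mu_\vx$, which by Lemma~\ref{lem:jac} is the sum of the positive Lyapunov exponents.

\emph{Step 2: the SRB property.} Keep the past fixed. For $y\in\cE_\vx^\bN$, let $\Theta(y)$ be the value of $\xi_0$ for the resulting bi-infinite word. Then $\Theta([\gamma])\subset I(\gamma)$, and $I(\gamma)$ has diameter at most $2R\lambda^n$. Let $A\subset\bR^{d_u}$ be compact, and let $A^\ve$ be its $\ve$-neighbourhood. For large $n$, each $\gamma\in\Gamma_n$ whose cylinder meets $\Theta^{-1}A$ has $I(\gamma)\subset A^\ve$. By \eqref{eq:gibbs}, \eqref{eq:lower} and disjointness,
\[
m_\vx(Y_n\cap\Theta^{-1}A)\le C\vol(A^\ve).
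\]
Average over $n$, use \eqref{eq:renewal}, and let $\ve\to0$. We obtain
\begin{equation}\label{eq:ac}
\Theta_*m_\vx\le C\vol .
\end{equation}

The past determines a word on $(-\infty,L]$. By Lemma~\ref{lem:paths}(a), the virtual orbits of this word are backward orbits of $f$ at times $k\le0$. They approach one another exponentially in the past, by \eqref{eq:shadow}. Their points $z_0$ form a $\cC^1$ graph over the variable $\xi_0$, by Lemma~\ref{lem:jac}. This graph is therefore a local unstable manifold.

By \eqref{eq:gibbs}, the conditional law of the future, given the past, is at most $Cm_\vx$. So \eqref{eq:ac} shows that $\mu_\vx|_{\Sigma_\vx}$ has absolutely continuous conditional measures on these manifolds. The iterates of $\Sigma_\vx$ cover almost everything, so $\pi_*\mu_\vx$ is SRB.

\emph{Step 3: the basin has positive volume.} By Birkhoff's theorem and \eqref{eq:shadow}, $m_\vx$-almost every $y$ has the following property:
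\begin{equation}\label{eq:generic}
\begin{minipage}{0.85\textwidth}
every point whose itinerary has a tail equal to a tail of the word of $y$ lies in the basin of $\pi_*\mu_\vx$.
\end{minipage}
\end{equation}
Take a bi-infinite sequence of loops at $\vx$ with a visit to $\vx$ at time $0$. Let $\omega^*$ be its word and $(z^*_k)$ its virtual orbit. Fix a visit $j\ge L$ to $\vx$. Each $z_k^*$ lies in the open set $O_{\omega^*_k}$. So, by \eqref{eq:shadow}, there are a ball $B$ around $\eta_0^*$ and a later visit $j'$ with this property: every virtual orbit of $\omega^*_{[0,j']}$ with $\eta_0\in B$ has $z_k\in O_{\omega^*_k}$ for $0\le k\le j$.

Let $Z\subset\cE_\vx^\bN$ be the cylinder given by the loops of $\omega^*$ between times $0$ and $j'$. Suppose that $\gamma\in\Gamma_n$ and $[\gamma]\subset Z$, with $n\ge j'$, and let $w$ be the word of $\gamma$. Every virtual orbit of $w_{[0,n+L]}$ with $\eta_0\in B$ has $z_k\in O_{w_k}$ for $0\le k\le n$. For $k\le j$ this is the choice of $B$ and $j'$. For $k\ge j$ it is Lemma~\ref{lem:paths}(a), applied to the part of $\gamma$ after time $j$.

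We can therefore repeat the proofs of disjointness and of \eqref{eq:ac}, with the past replaced by a prescribed value $\eta_0=\eta\in B$. This gives a map $\Theta_\eta:Z\to\bR^{d_u}$ with $(\Theta_\eta)_*(m_\vx|_Z)\le C\vol$. The itinerary of the point $(\Theta_\eta(y),\eta)$ is the word of $y$ on $[0,\infty)$. By \eqref{eq:generic}, the slice of the basin at height $\eta$ has volume at least $m_\vx(Z)/C$. By Fubini's theorem, $\pi_*\mu_\vx$ is physical.

\emph{Step 4: the basins cover almost every point.} By \eqref{eq:vol}, Lemma~\ref{lem:heavy} and the Borel--Cantelli lemma, the itinerary of almost every $x$ has only finitely many heavy prefixes. By Lemma~\ref{lem:paths}(d), it has a tail that is the word of an infinite path. This path visits some vertex infinitely often.

So almost every $x$ lies in one of the countably many sets $X_{\vx,j}$, where $\vx$ is now any vertex and $j\ge L$, defined as follows: the itinerary of $x$ on $[j-L,\infty)$ is the word of a sequence in $\cE_\vx^\bN$. Let $\nu$ be the image of $\Leb|_{X_{\vx,j}}$ in $\cE_\vx^\bN$. By \eqref{eq:vol},
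\[
\nu[\ell_1\cdots\ell_k]\le C_jW(\ell_1\cdots\ell_k).
\]
If $\cP_\vx<0$, the total mass of $\nu$ is at most $C_jW(\cE^k_\vx)\to0$. If $\vx$ is maximal, then $\nu\le Cm_\vx$ by \eqref{eq:gibbs}. By \eqref{eq:generic}, almost every point of $X_{\vx,j}$ then lies in the basin of $\pi_*\mu_\vx$.

Thus the physical measures are exactly the $\pi_*\mu_\vx$ with $\vx$ maximal. Proposition~\ref{prop:eq} gives their mixing.
\end{proof}

\begin{rem}\label{rem:du0}
If $d_u=0$, then $\vf^u=0$ and $\cP(0)=0$. So \eqref{eq:gap} gives $\#\cU_s<1$ for large $s$. All admissible words of length $2s+1$ are then safe, and the midpoints of their virtual orbits form a compact set disjoint from $\Delta\cup\partial X$. This set contains $f^s(X)$. The attractor therefore avoids the walls, which characterises the Markov maps of \cite{JL}.
\end{rem}

\begin{proof}[\bf\em Proof of Theorem~\ref{thm:stab}]
Extend $\psi$ to a continuous function on $M$ with compact support. Put $\bar\psi=\max_j\int\psi\,d\mu_j$ and $\vf_s=\vf^u+s\,\psi\circ\pi$. We prove the statement with $4\delta$ in place of $\delta$.

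Let $\nu_s$ be an equilibrium state of $\vf_s$ on $\Sigma$. Since $\cP(\vf^u)=0$, we have $\cP(\vf_s)\le s\int\psi\circ\pi\,d\nu_s$. As $s\to0$, every limit of $\nu_s$ is an equilibrium state of $\vf^u$, so it projects to a convex combination of the $\mu_j$. We can therefore fix $s>0$, and then $N$, such that
\begin{equation}\label{eq:N}
\cP(\vf_s)\le s(\bar\psi+\delta),\qquad W_{\vf_s}(\cL_N)\le e^{Ns(\bar\psi+2\delta)}.
\end{equation}

Assign to $x_k$ the letter $w_k=(i,l)$, where $x_k$ lies in the $i$-th piece of $\tilde f^{(k)}$ and $l$ is the first index with $x_k\in Q_l$. By compactness, if $\ve$ is small then $w_k\in\cA$, $x_k\in N_{w_k}$, and every subword of length $N$ of $(w_k)$ is admissible. By \eqref{eq:N}, the words of length $n$ that occur have total $\vf_s$-weight at most $Ce^{ns(\bar\psi+2\delta)}$.

Let $w$ be the word of $(x_k)_{k<n}$. This segment is a virtual orbit for the perturbed maps of (M3). By the last part of Lemma~\ref{lem:jac}, it is within $C\ve$ of an unperturbed virtual orbit of $w$. By \eqref{eq:shadow}, for small $\ve$,
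\[
\sum_{k<n}\psi(x_k)\le S_n(\psi\circ\pi)(\omega)+\delta n+C\qquad\text{whenever }\omega_{[0,n)}=w .
\]
So if $\sum_{k<n}\psi(x_k)>n(\bar\psi+4\delta)$, then $W(w)\le Ce^{-ns(\bar\psi+3\delta)}W_{\vf_s}(w)$. By Lemma~\ref{lem:jac} again, the points $x_0$ with word $w$ have volume at most $Ce^{C\ve^\alpha n}W(w)$. Summing over $w$ gives the bound $Ce^{(C\ve^\alpha-s\delta)n}$. Take $\ve$ small.
\end{proof}

\section{Typicality}\label{sec:typ}

We do not compare the dynamics of different parameters. We fix one list of words containing the admissible words of all nearby parameters. Each word marks a point of $M$, independently of the parameter. Since the walls move and these points do not, few parameters can place the walls near a substantial part of the weight.

\begin{proof}[\bf\em Proof of Theorem~\ref{thm:typ}]
The statement is local in the parameter. By Lemma~\ref{lem:model}, we may assume that the $f_t$ have models with the same $\cA$, $N_a$, $\kappa_a$, $g_{ab}$ and $\lambda$. We may also assume that the sets $K_a^t$ satisfy (T1), and that
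\[
\Delta_t^*=\bigcup_{a\ne b}K_a^t\cap K_b^t
\]
satisfies (T2). Virtual orbits and weights do not depend on $t$. We write $\cL_n(t)$, $\cU_s(t)$ and $\cP_t$ for the objects that do.

For each word $w=(w_k)_{|k|\le s}$, choose a virtual orbit and let $x_w=\kappa_{w_0}(z_0)$. There is $C_1$ such that, with $\ve_s=C_1\lambda^s$, for every $t$ and all $s$ large enough (depending on $t$),
\begin{equation}\label{eq:near}
w\in\cU_s(t)\quad\Longrightarrow\quad\dist(x_w,\Delta_t^*)\le\ve_s .
\end{equation}
Indeed, $w$ has a virtual orbit whose midpoint $x$ lies in $K^t_{w_0}$ and in the compact set $\bigcup_if_i(K_i^t)\subset\mathring X_t$. It has another whose midpoint $y$ is not in $O^t_{w_0}$. By \eqref{eq:shadow}, $y$ and $x_w$ are within $C\lambda^s$ of $x$. For large $s$, the geodesic from $x$ to $y$ lies in $\mathring X_t$, so $y\in K_b^t$ for some $b\ne w_0$. By connectedness, this geodesic meets $\Delta_t^*$.

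Fix $\beta>0$, a function $\vf\in\cC^0(\Omega)$, and a nonempty relatively open set $B\subset T$. Put $\cL_n(B)=\bigcup_{t\in B}\cL_n(t)$, and define
\[
Z_s=W_\vf(\cL_{2s+1}(B)),\qquad
Z_s(t)=W_\vf\big(\{w\in\cL_{2s+1}(B):\dist(x_w,\Delta^*_t)\le\ve_s\}\big),
\]
\[
E_s=\{t\in B:Z_s(t)>\ve_s^\beta Z_s\}.
\]
Let $t_1,\dots,t_q$ be a maximal $3\ve_s$-separated subset of $E_s$. By (T2), for large $s$ each $x_w$ is within $\ve_s$ of at most $C\ve_s^{-D}$ of the sets $\Delta^*_{t_j}$. Therefore
\[
q\,\ve_s^\beta Z_s\le\sum_{j=1}^qZ_s(t_j)\le C\ve_s^{-D}Z_s .
\]
So $E_s$ is covered by at most $C\ve_s^{-D-\beta}$ balls of radius $3\ve_s$. Since $\sum_s\ve_s^\beta<\infty$, the set $\limsup_sE_s$ has Hausdorff dimension at most $D+2\beta$.

Let $E(\beta)$ be the union of these sets, as $B$ ranges over a countable base of $T$ and $\vf$ over a countable dense subset of $\cC^0(\Omega)$. It also has dimension at most $D+2\beta$.

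Let $t\notin E(\beta)$, let $\vf$ be in the dense subset, and let $N\ge1$. By (T1) and compactness, the set of parameters for which a given word is admissible is closed. There are finitely many words of length $N$. Hence some $B\ni t$ in the base satisfies $\cL_N(B)=\cL_N(t)$. Cutting words into blocks of length $N$ gives
\[
Z_s\le C\,W_\vf(\cL_N(t))^{(2s+1)/N}.
\]
For large $s$, \eqref{eq:near} and $t\notin E_s$ give $W_\vf(\cU_s(t))\le Z_s(t)\le\ve_s^\beta Z_s$. Thus
\[
\limsup_{s\to\infty}\frac1{2s+1}\log W_\vf(\cU_s(t))\le\frac1N\log W_\vf(\cL_N(t))-\frac\beta2\log\frac1\lambda .
\]
Letting $N\to\infty$, we may replace the first term on the right by $\cP_t(\vf)$. Both sides of the resulting inequality are $1$-Lipschitz in $\vf$ for the supremum norm, unless the left side is $-\infty$ for all $\vf$. So the inequality holds for every continuous $\vf$. This is \eqref{eq:gap}, with $c=\frac\beta3\log\frac1\lambda$.

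The exceptional set is therefore contained in $E(\beta)$ for every $\beta>0$, and has dimension at most $D$.
\end{proof}

\begin{proof}[\bf\em Proof of Corollary~\ref{cor:dense}]
For small $t$, let $f_t:X+t\to X+t$ be equal to $f_i$ on $P_i+t$. It is piecewise hyperbolic, with walls $\Delta+t$, and (T1) holds. The condition $\dist(x,\Delta+t)\le\ve$ means that $x-t$ lies within $\ve$ of $\Delta$. So (T2) holds for every $D>\max\{D_0,d-1\}$, and Theorem~\ref{thm:typ} applies. The translation by $t$ conjugates $f^{[t]}$ to $f_t$. If the branches are $\cC^r$, then those of $f^{[t]}$ converge to them in $\cC^r$ near the sets $K_i$ as $t\to0$.
\end{proof}

\begin{proof}[\bf\em Proof of Corollary~\ref{cor:affine}]
Divide $[0,1)^d$ into $3^d$ equal half-open cubes. With the spectral splitting of $A$ and adapted norms, the map is piecewise hyperbolic on $X=\bT^d$, and its walls have dimension $d-1$. The map $f^{[t]}$ is obtained by replacing $b$ with $b+(A-I)t$. Since $A-I$ is invertible, Corollary~\ref{cor:dense} gives the claim near every $b$.
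\end{proof}

\appendix

\section{Extension of the branches}\label{app:ext}

\begin{lem}\label{lem:model}
Let $(f_t)$ be a transversal family with exponent $D$, and let $t^0\in T$. For $t$ near $t^0$, the maps $f_t$ have models with the same $\cA$, $N_a$, $\kappa_a$, $g_{ab}$ and $\lambda$. The sets $K_a^t$ satisfy \textup{(T1)}, and $\Delta_t^*=\bigcup_{a\ne b}K_a^t\cap K_b^t$ satisfies \textup{(T2)}.
\end{lem}

\begin{proof}
Let $\delta>0$ be small, and let $\{y_l\}$ be a finite $\delta/4$-dense subset of $X_{t^0}$. Put $\rho_t=\delta+t_1-t_1^0$, where $t_1$ is the first coordinate of $t$, and
\[
Q_l^t=\{x:\dist(x,y_l)\le\rho_t,\ \dist(x,y_{l'})\ge\rho_t\text{ for all }l'<l\}.
\]
For $t$ near $t^0$ these compact sets cover $X_t$, and the sets $K_i^t\cap Q_l^t$ satisfy (T1). Let $\cA$ consist of the pairs $(i,l)$ for which this intersection is nonempty at $t^0$. For the other pairs it remains empty near $t^0$.

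The set $\Delta_t^*$ lies in the union of $\Delta_t$ and the spheres of radius $\rho_t$ around the $y_l$. A given point is within $\ve$ of one of these spheres only if $t_1$ lies in a bounded number of intervals of length $2\ve$. Since $D\ge k-1$, (T2) follows.

For $a=(i,l)\in\cA$, choose $x_a\in K_a^{t^0}$, and let $N_a$ be the closed ball of radius $4\delta$ around $x_a$. Let $\kappa_a$ be the exponential map at $x_a$, composed with a linear map sending $\bR^{d_u}$ and $\bR^{d_s}$ isometrically onto the summands of the $i$-th splitting at $x_a$.

Let $\lambda_0$ be the constant of Definition~\ref{def:ph}. If a matrix $V$ satisfies \eqref{eq:H} with $\lambda_0$, then $\|v\|\le\max\{|v^s|,|(Vv)^u|\}$. So every matrix within $\rho$ of $V$ satisfies \eqref{eq:H} with $\lambda=(\lambda_0+\rho)/(1-\rho)$. Fix $\rho>0$ such that $\lambda<1$.

Suppose that $f_a(N_a)$ meets $N_b$. For small $\delta$, the map $F=\kappa_b^{-1}\circ f_a\circ\kappa_a$ is defined on the ball of radius $5\delta$ around $x_a$, with a $\cC^{1+\alpha}$ norm bounded independently of $\delta$. The splittings and norms are uniformly continuous on compact sets. So, for small $\delta$, the matrix $DF(0)$ is within $\rho/4$ of a matrix $V$ satisfying \eqref{eq:H} with $\lambda_0$. Let $\chi$ be a smooth function with values in $[0,1]$, supported in that ball, equal to $1$ on $N_a$, with $\|D\chi\|\le C/\delta$. Define
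\[
g_{ab}(z)=F(0)+DF(0)z+\chi(z)\big(F(z)-F(0)-DF(0)z\big).
\]
Then $\|Dg_{ab}-DF(0)\|\le C\delta^\alpha\le\rho/4$ everywhere. The average of $Dg_{ab}$ along any segment is within $\rho/2$ of $V$, which gives (M1). Condition (M2) is clear. For (M3), take $\tilde g_{ab}=g_{ab}+\chi\cdot(\tilde F-F)$, where $\tilde F$ represents the perturbed branch.

If $f_a(N_a)$ does not meet $N_b$, the same is true for small perturbations. In this case let $g_{ab}=\tilde g_{ab}$ be the map $(\xi,\eta)\mapsto(\lambda^{-1}\xi,\lambda\eta)$, followed by a translation so large that the image of $N_a$ misses $N_b$.
\end{proof}

\section{Gibbs measures and towers}\label{app:gibbs}

Let $\cE$ be a nonempty finite or countable set. For $x,y\in\cE^\bN$, let $s(x,y)$ be the number of initial symbols they share. Call $\Phi:\cE^\bN\to\bR$ \emph{locally H\"older} if there are $C$ and $\theta<1$ such that $|\Phi(x)-\Phi(y)|\le C\theta^{s(x,y)}$ whenever $s(x,y)\ge1$.

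\begin{thm}[{\cite[Chapter 2]{MU}; see also \cite{Sar,BS}}]\label{thm:gibbs}
Let $\Phi$ be locally H\"older, with $\sum_{\ell\in\cE}\sup_{[\ell]}e^\Phi<\infty$. Then
\[
\cP(\Phi)=\lim_k\frac1k\log\sum_{\ell_1,\dots,\ell_k}\ \sup_{[\ell_1\cdots\ell_k]}e^{S_k\Phi}
\]
is finite. There is an ergodic invariant probability measure $m$ such that $m[\ell_1\cdots\ell_k]$ is uniformly comparable to $e^{S_k\Phi-k\cP(\Phi)}$ on that cylinder. The logarithm of the Jacobian of $m$ is locally H\"older. Every invariant probability measure $m'$ with $\Phi\in L^1(m')$ satisfies $h_{m'}+\int\Phi\,dm'\le\cP(\Phi)$. If $\Phi\in L^1(m)$, equality holds exactly for $m'=m$.
\end{thm}

Given $\tau:\cE\to\bN$, the \emph{tower} is $\{(x,j):0\le j<\tau(x_1)\}$. Its map $F$ moves a point up one level, and sends the top point above $x$ to $(\sigma x,0)$. If $\tau$ is integrable, $m$ lifts to an invariant probability measure $\bar m$.

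\begin{thm}[{\cite[Theorem 3]{Y2}}]\label{thm:young}
Let $m$ be as above. Suppose that the values of $\tau$ have greatest common divisor one, and that $\sum_\ell m[\ell]e^{\ve\tau(\ell)}<\infty$ for some $\ve>0$. For $\theta_2<1$ close enough to $1$, there are $C$ and $\theta_3<1$ such that
\[
\Big|\int\psi_1\cdot\psi_2\circ F^n\,d\bar m-\int\psi_1\,d\bar m\int\psi_2\,d\bar m\Big|\le C\theta_3^n\|\psi_1\|\,\|\psi_2\|_\infty ,
\]
where $\|\psi\|=\|\psi\|_\infty+\sup|\psi(x,j)-\psi(y,j)|\,\theta_2^{-s(x,y)}$.
\end{thm}

\section{A distortion lemma}\label{app:jac}

\begin{lem}\label{lem:jac}
Given a model, there is a H\"older function $\vf^u:\Omega\to\bR$ with the following properties.
\begin{enumerate}[(a)]
\item Let $w$ be a word on $[p,q]$, with $-\infty\le p\le0\le q<\infty$. If $p$ is finite, fix $\eta_p$ with $|\eta_p|\le R$. The points $z_0$ of the virtual orbits with these data form a $\cC^1$ graph over a set $I\subset\bR^{d_u}$, and
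\[
C^{-1}W_{\vf^u}(w_{[0,q]})\le\vol I\le CW_{\vf^u}(w_{[0,q]}).
\]
\item If $\mu$ is ergodic on $\Sigma$ and $\mu\{r_0=\infty\}=0$, then $-\int\vf^u\,d\mu$ is the sum of the positive Lyapunov exponents of $\pi_*\mu$.
\item Let $p=0$, and replace the maps $g_{ab}$ at each time by maps $\tilde g_{ab}$ as in \textup{(M3)}. Each virtual orbit moves by at most $C\ve$, for fixed boundary data, and $\vol I\le Ce^{C\ve^\alpha q}W_{\vf^u}(w_{[0,q]})$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix a virtual orbit on $[p,q]$, and let $V_k=Dg_{w_kw_{k+1}}(z_k)$. These matrices satisfy \eqref{eq:H}, so the proof of Lemma~\ref{lem:virt} applies to bounded solutions of $v_{l+1}=V_lv_l$. For $e\in\bR^{d_u}$, there is a unique bounded solution on $[p,k]$ with $v_k^u=e$, and with $v_p^s=0$ if $p$ is finite. It satisfies $\|v_l\|\le|e|$ for all $l$. Write $v_k^s=B_ke$, so that $\|B_k\|\le1$. Let $J_k$ be the absolute value of the determinant of
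\[
e\longmapsto\big(V_k(e,B_ke)\big)^u .
\]
By \eqref{eq:H} this map is expanding. So $1\le J_k\le C$, and $\log J_k$ is a Lipschitz function of $(V_k,B_k)$. Define $\vf^u(\omega)=-\log J_0$, computed along the bi-infinite virtual orbit of $\omega$.

Suppose that two virtual orbits are both defined on $[k-2n,k+2n]$ and have the same letters there, with $n\ge1$. We claim that
\begin{equation}\label{eq:holder}
|\log J_k-\log\bar J_k|\le C\lambda^{\alpha n}.
\end{equation}
By \eqref{eq:shadow}, $\|V_l-\bar V_l\|\le C\lambda^{\alpha n}$ for $k-n\le l\le k$. Also by \eqref{eq:shadow}, replacing the left boundary condition with $v^s_{k-n}=0$ changes $B_k$ and $\bar B_k$ by at most $\lambda^n$. The two truncated linear problems are fixed point problems for $\lambda$-contractions that differ by at most $C\lambda^{\alpha n}$. So their solutions differ by at most $C\lambda^{\alpha n}$. This proves \eqref{eq:holder}, and shows that $\vf^u$ is H\"older.

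(a) The fixed point in Lemma~\ref{lem:virt} depends in a $\cC^1$ way on $\xi_q$, because the maps $G_{ab}$ have uniformly continuous derivatives. Its derivative solves the linear problem above. The map $\xi_q\mapsto\xi_0$ is injective, since $\xi_0$ and the data on $[p,0]$ determine $z_0$, and hence the whole orbit. Its Jacobian is $\prod_{0\le k<q}J_k^{-1}$. So the points $z_0$ form a $\cC^1$ graph. If $\omega_{[0,q]}=w_{[0,q]}$, then \eqref{eq:holder} gives
\[
\sum_{0\le k<q}\big|\log J_k+\vf^u(\sigma^k\omega)\big|\le C\sum_{0\le k<q}\lambda^{\alpha\min\{k,q-k\}/2}\le C .
\]
Integrating the Jacobian over $\{|\xi_q|\le R\}$ proves (a).

(b) Along a bi-infinite orbit, the graphs of the $B_k$ form an invariant family of uniformly expanded $d_u$-planes. The forward bounded solutions form a complementary family, which is uniformly contracted. Almost every virtual orbit is an orbit of $f$ inside the open sets $O_a$, where $V_k$ represents $Df$ in the charts. Hence the averages of $\log J_k$ converge to the sum of the positive exponents.

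(c) The perturbed and unperturbed fixed point problems are $\lambda$-contractions that differ by at most $C\ve$. So the orbits differ by at most $C\ve$, and the matrices $V_k$ by at most $C\ve^\alpha$. The same comparison for the linear problems shows that $B_k$, and then $\log J_k$, changes by at most $C\ve^\alpha$. The Jacobian formula in (a) gives the bound.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BG} V. Baladi, S. Gou\"ezel, \emph{Banach spaces for piecewise cone-hyperbolic maps}, J. Mod. Dyn. 4 (2010), 91--137.

\bibitem{Bo} R. Bowen, \emph{Equilibrium states and the ergodic theory of Anosov diffeomorphisms}, Lecture Notes in Math. 470, Springer, 1975.

\bibitem{BD} H. Bruin, J. H. B. Deane, \emph{Piecewise contractions are asymptotically periodic}, Proc. Amer. Math. Soc. 137 (2009), 1389--1395.

\bibitem{Bu1} J. Buzzi, \emph{No or infinitely many a.c.i.p. for piecewise expanding $C^r$ maps in higher dimensions}, Comm. Math. Phys. 222 (2001), 495--501.

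\bibitem{Bu2} J. Buzzi, \emph{Subshifts of quasi-finite type}, Invent. Math. 159 (2005), 369--406.

\bibitem{BCS} J. Buzzi, S. Crovisier, O. Sarig, \emph{Strong positive recurrence and exponential mixing for diffeomorphisms}, arXiv:2501.07455.

\bibitem{BS} J. Buzzi, O. Sarig, \emph{Uniqueness of equilibrium measures for countable Markov shifts and multidimensional piecewise expanding maps}, Ergodic Theory Dynam. Systems 23 (2003), 1383--1400.

\bibitem{Ch} N. Chernov, \emph{Statistical properties of piecewise smooth hyperbolic systems in high dimensions}, Discrete Contin. Dyn. Syst. 5 (1999), 425--448.

\bibitem{Cl} V. Climenhaga, \emph{Specification and towers in shift spaces}, Comm. Math. Phys. 364 (2018), 441--504.

\bibitem{Co} W. J. Cowieson, \emph{Absolutely continuous invariant measures for most piecewise smooth expanding maps}, Ergodic Theory Dynam. Systems 22 (2002), 1061--1078.

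\bibitem{De} M. F. Demers, \emph{Uniqueness and exponential mixing for the measure of maximal entropy for piecewise hyperbolic maps}, Discrete Contin. Dyn. Syst. 41 (2021), 217--256.

\bibitem{DL} M. F. Demers, C. Liverani, \emph{Stability of statistical properties in two-dimensional piecewise hyperbolic maps}, Trans. Amer. Math. Soc. 360 (2008), 4777--4814.

\bibitem{GP} J. P. Gaiv\~ao, B. Pires, \emph{Multi-dimensional piecewise contractions are asymptotically periodic}, arXiv:2405.08444.

\bibitem{GP2} J. P. Gaiv\~ao, B. Pires, \emph{Multidimensional contracted rotations}, arXiv:2509.17639.

\bibitem{JL} S. Jain, C. Liverani, \emph{Piecewise contractions}, arXiv:2404.02371.

\bibitem{LN} M. Laurent, A. Nogueira, \emph{Rotation number of contracted rotations}, J. Mod. Dyn. 12 (2018), 175--191.

\bibitem{MU} R. D. Mauldin, M. Urba\'nski, \emph{Graph directed Markov systems}, Cambridge Tracts in Math. 148, Cambridge University Press, 2003.

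\bibitem{NPR} A. Nogueira, B. Pires, R. A. Rosales, \emph{Asymptotically periodic piecewise contractions of the interval}, Nonlinearity 27 (2014), 1603--1610.

\bibitem{Pal} J. Palis, \emph{A global view of dynamics and a conjecture on the denseness of finitude of attractors}, Ast\'erisque 261 (2000), 335--347.

\bibitem{Pe} Ya. B. Pesin, \emph{Dynamical systems with generalized hyperbolic attractors: hyperbolic, ergodic and topological properties}, Ergodic Theory Dynam. Systems 12 (1992), 123--151.

\bibitem{Sar} O. Sarig, \emph{Existence of Gibbs measures for countable Markov shifts}, Proc. Amer. Math. Soc. 131 (2003), 1751--1758.

\bibitem{Sat} E. A. Sataev, \emph{Invariant measures for hyperbolic maps with singularities}, Russian Math. Surveys 47 (1992), 191--251.

\bibitem{Sau} B. Saussol, \emph{Absolutely continuous invariant measures for multidimensional expanding maps}, Israel J. Math. 116 (2000), 223--248.

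\bibitem{Ts1} M. Tsujii, \emph{Piecewise expanding maps on the plane with singular ergodic properties}, Ergodic Theory Dynam. Systems 20 (2000), 1851--1857.

\bibitem{Ts2} M. Tsujii, \emph{Absolutely continuous invariant measures for expanding piecewise linear maps}, Invent. Math. 143 (2001), 349--373.

\bibitem{Wa} P. Walters, \emph{An introduction to ergodic theory}, Graduate Texts in Math. 79, Springer, 1982.

\bibitem{Y1} L.-S. Young, \emph{Statistical properties of dynamical systems with some hyperbolicity}, Ann. of Math. 147 (1998), 585--650.

\bibitem{Y2} L.-S. Young, \emph{Recurrence times and rates of mixing}, Israel J. Math. 110 (1999), 153--188.

\end{thebibliography}

\end{document}
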